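\documentclass[11pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\lc}{lc}

\title{Distance-two colouring of planar graphs\\ within an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distance-$2$ chromatic number $\chi_2(G)$ of a graph $G$ is the chromatic number of its square. It is NP-hard to compute for planar graphs, and a series of papers has lowered the ratio within which it can be approximated.
We prove that for every planar graph it lies within an absolute additive constant of an explicit density parameter, and hence of its fractional relaxation. A colouring that is optimal up to this constant can be found in polynomial time, so the best asymptotic approximation ratio is $1$.
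By the same method, planar graphs of maximum degree $d$ have linear chromatic number $d/2+O(1)$, as trees do, with no assumption on the girth.
We also confirm, for each fixed $k$ and up to an additive constant, a conjecture of Amini, Esperet and van den Heuvel on $k$-frugal colouring.

\smallskip
{\footnotesize
{\em Keywords}: distance colouring, planar graphs, approximation, linear colouring, frugal colouring.}
\end{abstract}

\section{Introduction}\label{sec:intro}

We begin with two theorems on edge-colouring.

Shannon~\cite{Sha49} showed in 1949 that $3d/2$ colours suffice for the edges of a multigraph of maximum degree $d$. This is the right answer in the worst case, a triangle with edges of multiplicity $d/2$, but it is wasteful for many other multigraphs.

The Goldberg--Seymour Conjecture, proved by Chen, Jing and Zang~\cite{CJZ}, gives a nearly exact answer for {\em each} multigraph. Up to one colour, the only obstacles are a vertex of large degree and a dense odd set of vertices.

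For colouring the square of a planar graph, the counterpart of Shannon's Theorem is Wegner's Conjecture from 1977~\cite{Weg77}: $\lfloor 3d/2\rfloor+1$ colours suffice if the maximum degree is $d\ge 8$. This was confirmed asymptotically by Havet, van den Heuvel, McDiarmid and Reed~\cite{HHMR08}, and very recently for all large $d$~\cite{Weg26}. Our subject is the counterpart of the second theorem.
\begin{quote}\em
How closely can one describe, and efficiently attain, the number of colours needed for the square of a given planar graph?
\end{quote}

Let us fix the parameters. The {\em distance-$2$ chromatic number} $\chi_2(G)$ of a graph $G$ is the chromatic number of the graph $G^2$ that joins distinct vertices at distance at most $2$ in $G$. In other words, we ask that no colour be repeated on any closed neighbourhood $N[v]$. The problem arises in the estimation of sparse Hessians~\cite{McC83} and in broadcast scheduling~\cite{RaLl93}.

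Lloyd and Ramanathan~\cite{LlRa92,RaLl93} proved that computing $\chi_2$ is NP-hard for planar graphs, and gave a constant-factor approximation. The asymptotic ratio was lowered to $9/5$ by Agnarsson and Halld\'orsson~\cite{AgHa03} and to $5/3$ by Molloy and Salavatipour~\cite{MoSa05}. The results of~\cite{HHMR08,Weg26} locate $\chi_2$ within an asymptotic factor of $3/2$. These guarantees rest on the lower bound $d+1$, and no such comparison can give a ratio below $3/2$. We know of no earlier guarantee below $3/2$ for all planar graphs.

To do better we need a lower bound that detects odd sets. For $U\subseteq V(G)$, let $m(U)$ be the number of vertices $x$ with $|N[x]\cap U|\ge2$. If $G$ has maximum degree $d$, define
\begin{align*}
\rho(G):=\max\left\{d+1,\ \max_{U}\frac{2m(U)}{|U|-1}\right\},
\end{align*}
where $U$ ranges over the vertex sets of odd size at least $3$. We write $\chi_f$ for the fractional chromatic number.

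\begin{proposition}\label{prop:lower}
Every graph $G$ of maximum degree $d$ satisfies $\rho(G)\le\chi_f(G^2)\le\chi_2(G)$ and $\rho(G)\le 3(d+1)/2$.
\end{proposition}

Our main result is that for planar graphs this lower bound is never wrong by more than a constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every planar graph $G$ satisfies
\[
\rho(G)\le\chi_2(G)\le\rho(G)+C.
\]
A proper colouring of $G^2$ with at most $\rho(G)+C$ colours can be found in polynomial time.
\end{theorem}

\noindent
Thus the asymptotic approximation ratio is $1$. Some additive error in the algorithm is unavoidable unless $\mathrm{P}=\mathrm{NP}$. The argument also gives a short proof of Wegner's bound up to an additive constant.

The method settles a second question. A proper colouring is {\em $k$-frugal}~\cite{HMR97} if no colour occurs more than $k$ times in any neighbourhood, so $k=1$ is distance-$2$ colouring. It is {\em acyclic} if every cycle receives at least three colours. The {\em linear chromatic number} $\lc(G)$, introduced by Yuster~\cite{Yus98}, is the least number of colours in an acyclic $2$-frugal colouring. It is at least $\lceil d/2\rceil+1$, with equality for trees. For planar graphs, Esperet, Montassier and Raspaud~\cite{EMR08} proved an upper bound of $d+O(1)$, and Li, Wang and Raspaud~\cite{LWR11} one of $9d/10+O(1)$. Cranston and Yu~\cite{CrYu11} obtained $\lceil d/2\rceil+4$ under the assumption of girth at least $5$. To our knowledge, it has remained open whether a bound of this form holds without a girth assumption.

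For general $k$, Amini, Esperet and van den Heuvel~\cite{AEH07} proved that planar graphs have $k$-frugal colourings with $2d/k+O(1)$ colours. Extending Wegner's Conjecture, they proposed a bound consisting of a small explicit constant and the main term
\begin{align*}
\sigma_k(d):=
\begin{cases}
d/k & 2\mid k\\
3d/(3k-1) & 2\nmid k
\end{cases}.
\end{align*}

\begin{theorem}\label{thm:frugal}
For each $k\ge2$ there is a constant $C_k$ such that every planar graph $G$ of maximum degree $d$ has an acyclic $k$-frugal colouring with at most $\sigma_k(d)+C_k$ colours. In particular, $\lc(G)\le d/2+C_2$.
\end{theorem}

\noindent
The main term is sharp for every $k$ (Proposition~\ref{prop:sharp}). Our constants are very large, and we do not obtain the exact bound conjectured in~\cite{AEH07}.

Our approach has a parallel in the treatment of distance colouring by Kang and van Loon~\cite{KaLo19}. They measure planar graphs against trees, which are coloured optimally by one greedy sweep away from a root, and against Shannon multigraphs with trees attached. For their general upper bound on distance edge-colouring, following Faudree {\em et al.}~\cite{FSGT90}, they first take an ordinary edge-colouring of a multigraph and then use planar sparsity to resolve the conflicts that remain. There the second stage multiplies the number of colours by a constant. We also use two stages, but organise the second as a tree-like sweep, and then it only {\em adds} a constant (Theorem~\ref{thm:repair}).

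The device of viewing a vertex as an edge between two of its neighbours is central to~\cite{HHMR08} and to its extension in~\cite{AEH13}. Those papers apply it inside a reducible configuration and invoke an asymptotic theorem on list edge-colouring. We apply it to the whole graph at once. Since we permute colours, our proof does not extend to lists.

\begin{problem}
What is the least valid constant $C$ in Theorem~\ref{thm:main}? Does the upper bound hold for the list chromatic number of $G^2$?
\end{problem}

\subsubsection*{Structure of the paper}

Section~\ref{sec:skeleton} contains the proof of Proposition~\ref{prop:lower} and the construction of the multigraph. In Section~\ref{sec:repair} we show how to repair a colouring that has few repetitions in each neighbourhood. Theorems~\ref{thm:main} and~\ref{thm:frugal} are deduced in Section~\ref{sec:planar}. That section closes with an extension beyond planar graphs and with examples marking the limits of the results.

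\subsubsection*{Notation and terminology}

Graphs are finite and simple. Multigraphs may have parallel edges but no loops. We write $\Delta(H)$ and $\chi'(H)$ for the maximum degree and the chromatic index of a multigraph $H$.

A {\em system} $(V,\cS)$ consists of a finite set $V$ of {\em elements} and a finite indexed family $\cS$ of subsets of $V$, its {\em members}. Members with different indices count as distinct even if they are equal as sets. The {\em incidence graph} has vertex set $V\cup\cS$ and joins each member to its elements.

Given a colouring $c$ of $V$, the {\em defect} of $A\subseteq V$ is $\df(A):=|A|-|c(A)|$, and $A$ is {\em rainbow} if its defect is $0$. Passing to a subset does not raise the defect. Adding one element, or recolouring one element, raises it by at most $1$.

\subsubsection*{An ordering used throughout}

Let $<$ be a linear order on the vertices of a graph. A vertex $u$ is {\em reachable} from $v$ if $u<v$ and there is a path of length at most $4$ from $v$ to $u$ whose internal vertices are all greater than $v$. The {\em width} of the order is the largest number of vertices reachable from one vertex. (The least possible width is one less than the strong $4$-colouring number.)

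\begin{theorem}[Kierstead and Yang~\cite{KiYa03}, Dvo\v{r}\'ak~\cite{Dvo13}]\label{thm:order}
There is a positive integer $w$ such that every planar graph has an order of width at most $w$, and such an order can be found in polynomial time.
\end{theorem}

\noindent
For the existence statement one may take $w=20$~\cite{HOQRS17}.

For positive integers $a$ and $s$, we call a system {\em $(a,s)$-sparse} if its incidence graph is equipped with an order of width at most $a$ and any three distinct members have at most $s$ common elements.

\section{Multigraphs}\label{sec:skeleton}

The lower bound is the usual odd-set count for matchings.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Every closed neighbourhood is a clique in $G^2$, so $\chi_f(G^2)\ge d+1$. The vertices of an independent set of $G^2$ have pairwise disjoint closed neighbourhoods in $G$. If $|U|$ is odd, at most $(|U|-1)/2$ of them are therefore counted by $m(U)$. This gives $\chi_f(G^2)\ge\rho(G)$. Finally, $2m(U)\le\sum_{u\in U}|N[u]|\le(d+1)|U|$, and $|U|/(|U|-1)\le3/2$ for $|U|\ge3$.
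\end{proof}

Now let $(V,\cS)$ be an $(a,s)$-sparse system. We always assume that every element lies in at least two members. This can be arranged by adding singleton members at the end of the order. Each of them is a leaf of the incidence graph and reaches just one vertex, so the system stays $(a,s)$-sparse.

For $x\in V$, let $f(x)<g(x)$ be the first two members containing $x$. The {\em skeleton} of the system is the multigraph on vertex set $\cS$ which has, for each $x\in V$, an edge joining $f(x)$ and $g(x)$. We identify this edge with $x$. The {\em core} of a member $T$ is
\[
T^\circ:=\{x\in T : f(x)=T\text{ or }g(x)=T\},
\]
that is, the set of edges at $T$ in the skeleton. Throughout, we put
\[
h:=sa^2.
\]
The skeleton misses only a bounded part of each member, and it resembles a rooted tree in that each of its vertices has few earlier neighbours.

\begin{lemma}\label{lem:core}
Let $T$ be a member of an $(a,s)$-sparse system. Then $|T\setminus T^\circ|\le h$, and $T$ has at most $a$ distinct earlier neighbours in the skeleton.
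\end{lemma}

\begin{proof}
Let $x\in T\setminus T^\circ$, so $f(x)<g(x)<T$. If $x<T$, then $x$ is reachable from $T$, and this accounts for at most $a$ elements. If $x>T$, then both $f(x)$ and $g(x)$ are reachable from $T$ through $x$. There are at most $\binom a2$ choices for this pair, and each pair has at most $s$ common elements in $T$. Hence $|T\setminus T^\circ|\le a+s\binom a2\le h$.

For each earlier neighbour $S$ of $T$, choose $x$ with $f(x)=S$ and $g(x)=T$. Either $x$ or $S$ is reachable from $T$, according as $x<T$ or $x>T$. Distinct neighbours give distinct reachable vertices.
\end{proof}

We also need a count of the pairs of elements that share a member.

\begin{lemma}\label{lem:pairs}
Let $(V,\cS)$ be $(a,s)$-sparse, let $X,Y\subseteq V$, and let $\cT\subseteq\cS$ be such that $|T\cap X|\le\gamma$ for all $T\in\cT$. The number of ordered pairs $(x,y)\in X\times Y$ of distinct elements lying in a common member of $\cT$ is at most
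\[
a(a+1)|X|+a(\gamma+1)|Y|.
\]
\end{lemma}

\begin{proof}
For each such pair fix $T\in\cT$ containing $x$ and $y$. One of the following holds.
\begin{enumerate}
\item $T<y$. Given $y$, there are at most $a$ choices for $T$ and then at most $\gamma$ for $x$. This gives at most $a\gamma|Y|$ pairs.
\item $y<T<x$. Given $x$, there are at most $a$ choices for $T$ and then at most $a$ for $y$. This gives at most $a^2|X|$ pairs.
\item $x<T$ and $y<T$. The smaller of $x$ and $y$ is reachable from the larger through $T$. This gives at most $a|X|+a|Y|$ pairs.\qedhere
\end{enumerate}
\end{proof}

\section{Repairing a colouring}\label{sec:repair}

By Lemma~\ref{lem:core}, a proper edge-colouring of the skeleton gives every member defect at most $h$. In this section we remove the remaining repetitions. The point is that the cost depends neither on the number of colours nor on the sizes of the members.

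\begin{theorem}\label{thm:repair}
For all positive integers $a,s,b$ there is a constant $C(a,s,b)$ with the following property. Suppose that an $(a,s)$-sparse system has a colouring with $q$ colours in which every member has defect at most $b$. Then it has a colouring with at most $q+C(a,s,b)$ colours in which every member is rainbow. The second colouring can be computed from the first in polynomial time.
\end{theorem}

\noindent
One would like to give new colours to a few offending elements of each member. The difficulty is that a single member $S$ may then receive new colours from very many later members. We therefore let the offending elements of $S$ exchange colours among themselves, until only a bounded number of them still offend.

\begin{proof}
Let $(V,\cS)$ be the system, and set
\[
r:=a^2(h+3),\qquad M:=2^a(b+h+r),\qquad \ell:=h+7a^2(a+1)M.
\]
We modify the given colouring by permuting colours, and we mark some elements as {\em discarded}. A discarded element keeps its colour until the very end, and counts towards defects. We always write $c$ for the current colouring.

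The {\em pool} of a member $S$ is $\{x: f(x)=S\}$. The pools partition $V$. There is one stage for each member, in increasing order, and stage $S$ affects only the pool of $S$. Once a stage is over, the undiscarded elements of its pool are {\em settled}. We maintain the following property.
\begin{equation}\label{eqn:invariant}
\text{Distinct settled elements in a common member have distinct colours.}
\end{equation}
An unsettled element $x$ {\em clashes in} a member $T$ if $x\in T$ and some settled element of $T$ has colour $c(x)$. A {\em rotation} of a set $Q=\{x_0,\dots,x_{n-1}\}$, listed in an arbitrary fixed way, gives each $x_i$ the colour held by $x_{i+j}$, for some $j$ independent of $i$, with indices modulo $n$. For the empty set it does nothing.

Stage $S$ consists of three steps.
\begin{description}
\item[Step 1.] Discard as few elements of the pool as possible so that the rest of the pool, together with the settled elements of $S$, is rainbow. By~\eqref{eqn:invariant}, this takes at most $\df(S)$ elements. Then discard each remaining element of the pool whose colour occurs on an element reachable from $S$. This takes at most $a$ more. Let $P$ be what is left of the pool.
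\item[Step 2.] For each member $T>S$, let $P_T:=\{x\in P: g(x)=T\}$. Apply to $P_T$ a rotation that minimises the number of its elements clashing in some member other than $T$.
\item[Step 3.] Let $P^*$ be the set of elements of $P$ that now clash in some member. Apply to $P^*$ a rotation that minimises the number of its elements clashing in some member. Discard those that still do.
\end{description}

The set $c(P)$ does not change during Steps~2 and~3. Hence $P$ stays rainbow, none of its elements clashes in $S$, and none of its colours occurs on a settled element reachable from $S$. Every $x\in P$ satisfies $x>S$, since otherwise $x$ would itself be reachable from $S$ and would have been discarded. At the end of the stage the undiscarded elements of $P$ have distinct colours and clash nowhere, so~\eqref{eqn:invariant} is preserved.

It remains to show that each member has few discarded elements. The first two claims concern a fixed stage $S$, at any time after Step~1. Let $Z$ be the set of settled elements that have a colour in $c(P)$ and share a member with some element of $P$. Every clash of an element of $P$ is caused by an element of $Z$.

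\begin{claim}\label{clm:blockers}
Each colour occurs at most $a$ times on $Z$.
\end{claim}

\begin{proof}
Let $z\in Z$, and choose $x\in P$ and a member $T$ containing $x$ and $z$. No settled element of $S$ has a colour in $c(P)$, so $T\ne S$. As $f(x)=S$, we have $T>S$. Recall also that $x>S$.

If $z<S$, then the path $S,x,T,z$ shows that $z$ is reachable from $S$, contrary to $c(z)\in c(P)$. So $z>S$. Since $z$ is settled, $f(z)<S$, and the path $S,x,T,z,f(z)$ shows that $f(z)$ is reachable from $S$. Thus $Z$ is covered by at most $a$ members, and the claim follows from~\eqref{eqn:invariant}.
\end{proof}

\begin{claim}\label{clm:rotate}
Let $Q\subseteq P$, and let $\cT\subseteq\cS$ be such that $|T\cap Q|\le\gamma$ for all $T\in\cT$. After a suitable rotation of $Q$, at most $a^2(\gamma+3)$ elements of $Q$ clash in a member of $\cT$.
\end{claim}

\begin{proof}
We may assume $Q\ne\emptyset$. Let $Y$ be the set of elements of $Z$ with a colour in $c(Q)$. Then $|Y|\le a|Q|$ by Claim~\ref{clm:blockers}. By Lemma~\ref{lem:pairs}, the number of pairs $(x,y)\in Q\times Y$ in a common member of $\cT$ is at most
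\[
a(a+1)|Q|+a^2(\gamma+1)|Q|\le a^2(\gamma+3)|Q|.
\]
As $Q$ is rainbow, for each such pair exactly one of the $|Q|$ rotations gives $x$ the colour of $y$. Every clash in a member of $\cT$ arises in this way, so the claim follows by averaging over the rotations.
\end{proof}

The rotations may create new repetitions in later members. The purpose of Step~2 is to keep this under control.

\begin{claim}\label{clm:defect}
At all times, every member $T$ satisfies $\df(T^\circ)+h+r\le M$. In every stage, $|P^*\cap P_T|\le M$ for all $T$.
\end{claim}

\begin{proof}
Write $\delta(T):=\df(T^\circ)+h+r$. Initially $\delta(T)\le b+h+r$.

Consider a stage $S$. Each set $P_T$ is contained in $S^\circ$ and in $T^\circ$, and is disjoint from every other core. So Step~2 does not change the defect of any core.

For any member $T'\notin\{S,T\}$ we have $P_T\cap T'\subseteq T'\setminus T'^\circ$, and so $|P_T\cap T'|\le h$ by Lemma~\ref{lem:core}. By Claim~\ref{clm:rotate}, after Step~2 at most $r$ elements of $P_T$ clash in a member other than $T$. (Clashes are only with settled elements, so the rotations of different sets $P_T$ do not interfere.) Deleting from $T$ all the elements of $P_T$ that clash in $T$ leaves $c(T)$ unchanged, so there are at most $\df(T)\le\df(T^\circ)+h$ of those. At the start of Step~3 we therefore have
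\begin{equation}\label{eqn:few}
|P^*\cap P_T|\le\delta(T).
\end{equation}

Step~3 permutes colours within $S^\circ$ and does not touch members earlier than $S$. For $T>S$ it recolours at most $|P^*\cap P_T|$ elements of $T^\circ$. By~\eqref{eqn:few}, it at most doubles $\delta(T)$, and it leaves $\delta(T)$ unchanged unless $S$ is an earlier neighbour of $T$ in the skeleton. By Lemma~\ref{lem:core} there are at most $a$ such stages for each $T$. Hence $\delta(T)\le M$ always, and~\eqref{eqn:few} gives the second assertion.
\end{proof}

\begin{claim}\label{clm:discarded}
After the last stage, every member contains at most $\ell$ discarded elements.
\end{claim}

\begin{proof}
Consider a stage $S$. Step~1 discards at most $\df(S^\circ)+h+a\le M+a$ elements. By Lemma~\ref{lem:core} and Claim~\ref{clm:defect}, every member other than $S$ contains at most $M+h\le2M$ elements of $P^*$. There are no clashes in $S$, so by Claim~\ref{clm:rotate} Step~3 discards at most $a^2(2M+3)$ elements. In all, at most $7a^2M$ elements are discarded from any one pool.

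The core of a member $T$ is covered by the pool of $T$ and the pools of its at most $a$ earlier neighbours in the skeleton. At most $h$ elements of $T$ lie outside the core. The claim follows.
\end{proof}

Let $D$ be the graph on the discarded elements in which two are adjacent if they share a member. For any $W\subseteq V(D)$, apply Lemma~\ref{lem:pairs} with $X=Y=W$, $\cT=\cS$ and $\gamma=\ell$. It shows that the degree sum of $D[W]$ is at most $a(a+\ell+2)|W|$. Thus $D$ is $a(a+\ell+2)$-degenerate, and we can colour it greedily with
\[
C(a,s,b):=a(a+\ell+2)+1
\]
new colours. Together with~\eqref{eqn:invariant}, this makes every member rainbow. Each rotation is selected from at most $|V|$ candidates, so the whole procedure takes polynomial time.
\end{proof}

\section{Planar graphs}\label{sec:planar}

To apply Theorem~\ref{thm:repair}, we transfer the order of a planar graph to systems made from its neighbourhoods.

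\begin{lemma}\label{lem:transfer}
Let $G$ have an order of width at most $w$. Let $(V(G),\cS)$ be a system obtained by choosing, for each vertex $v$, at most $p$ subsets of $N[v]$. Then its incidence graph has an order of width at most $(w+1)(p+1)$.
\end{lemma}

\begin{proof}
Let the {\em block} of $v$ consist of the element $v$ and the members chosen for $v$. List the blocks in the order of $G$, each in any internal order. An edge of the incidence graph lies within a block or joins the blocks of two adjacent vertices.

Suppose that something in the block of $u$ is reachable from something in the block of $v\ne u$. The witnessing path projects to a walk of length at most $4$ from $v$ to $u<v$ in $G$, in which all vertices but the last are at least $v$. The part of this walk after its last visit to $v$ contains a path showing that $u$ is reachable from $v$. So the vertices reachable from any one vertex of the incidence graph lie in at most $w+1$ blocks.
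\end{proof}

\subsection{Distance-two colouring}\label{sub:square}

We use the Goldberg--Seymour Theorem in the following form. The bound is due to Chen, Jing and Zang, and for the algorithm we refer to Chen, Hao, Yu and Zang.

\begin{theorem}[\cite{CJZ,CHYZ}]\label{thm:GS}
Every multigraph $H$ has a proper edge-colouring with at most
\[
\max\left\{\Delta(H)+1,\ \max_U\left\lceil\frac{2|E(H[U])|}{|U|-1}\right\rceil\right\}
\]
colours, where $U$ ranges over the vertex sets of odd size at least $3$. Such a colouring can be found in time polynomial in $|V(H)|$ and $|E(H)|$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:lower} we need only construct the colouring. We may assume that $G$ has no isolated vertices. Consider the system of closed neighbourhoods $(N[v])_{v\in V(G)}$. Every vertex lies in at least two members, so no singletons need be added. Since $G$ contains no $K_{3,3}$, three distinct vertices have at most two common neighbours, and their closed neighbourhoods have at most five common elements. By Theorem~\ref{thm:order} and Lemma~\ref{lem:transfer}, the system is $(a,5)$-sparse with $a=2w+2$.

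Let $H$ be its skeleton, and identify the vertex $N[v]$ of $H$ with $v$. If $G$ has maximum degree $d$, then $\Delta(H)\le d+1$. The edge $x$ of $H$ joins two vertices of $N[x]$, so $|E(H[U])|\le m(U)$ for every $U\subseteq V(G)$. By Theorem~\ref{thm:GS}, we can find a proper edge-colouring of $H$ with at most $\rho(G)+1$ colours.

Viewed as a colouring of $V(G)$, this makes every core rainbow. By Lemma~\ref{lem:core}, every closed neighbourhood has defect at most $5a^2$. Theorem~\ref{thm:repair} turns it into a proper colouring of $G^2$ with at most $\rho(G)+1+C(a,5,5a^2)$ colours. Each step takes polynomial time.
\end{proof}

Independently of Theorem~\ref{thm:GS}, the proof shows that
\[
\chi'(H)\le\chi_2(G)\le\chi'(H)+C(a,5,5a^2),
\]
the first inequality because the line graph of $H$ is a subgraph of $G^2$. So Shannon's Theorem already gives $\chi_2(G)\le3d/2+O(1)$. Likewise, the edge-colouring algorithm of Sanders and Steurer~\cite{SaSt08} already gives asymptotic ratio $1+\varepsilon$ for every $\varepsilon>0$.

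\subsection{Linear and frugal colouring}\label{sub:frugal}

Here the skeleton is coloured with the help of Petersen's $2$-factor theorem, as is standard for frugal edge-colouring, cf.~\cite{AEH07}.

\begin{proof}[Proof of Theorem~\ref{thm:frugal}]
Assume $d\ge1$, and fix an order of $G$ of width at most $w$. The system of open neighbourhoods, with singletons added where necessary, is $(2w+2,2)$-sparse. Let $H$ be its skeleton, and let $b:=2(2w+2)^2$. Then $\Delta(H)\le d$, and $|N(v)\setminus N(v)^\circ|\le b$ for all $v$.

We may extend $H$ to a $2\lceil d/2\rceil$-regular multigraph. By Petersen's theorem, $E(H)$ therefore splits into $\lceil d/2\rceil$ {\em layers}, each of maximum degree at most $2$. If $k$ is even, we use one colour for each group of $k/2$ layers, and $\lceil d/k\rceil$ colours in all. If $k$ is odd, we use three colours for each group of $(3k-1)/2$ layers: one layer is split into three matchings, and each matching is combined with $(k-1)/2$ of the other layers. This takes $3\lceil d/(3k-1)\rceil$ colours. In both cases the last group is padded with empty layers. We obtain a colouring $c$ of $V(G)=E(H)$ with at most $\sigma_k(d)+3$ colours, none of which occurs more than $k$ times on any core $N(v)^\circ$.

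Now we define a second system. For each vertex $v$, split $N(v)^\circ$ into $k$ rainbow parts, possibly empty, and add the rest of $N(v)$ to the first part. This partitions $N(v)$ into $k$ sets of defect at most $b$. Let $R_v$ consist of $v$ and its earlier neighbours in $G$, so that $|R_v|\le w+1\le b$. The members of the second system are these $k+1$ sets, for all $v$.

Take three distinct members. If one of them is some $R_v$, they have at most $w+1$ common elements. If two are parts of the same neighbourhood, they have none. Otherwise they have at most two, since $G$ contains no $K_{3,3}$. By Lemma~\ref{lem:transfer}, the system is $((w+1)(k+2),w+1)$-sparse. By Theorem~\ref{thm:repair}, there is a colouring with at most $\sigma_k(d)+C_k$ colours in which all its members are rainbow, where $C_k$ depends only on $k$.

This colouring is proper, because each edge lies in some $R_v$. It is $k$-frugal, because each neighbourhood is a union of $k$ rainbow sets. It is acyclic, because if $v$ is the last vertex of a cycle in the order, then $R_v$ contains $v$ and both its neighbours on the cycle.
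\end{proof}

\subsection{Other sparse classes}\label{sub:sparse}

Planarity entered only through Theorem~\ref{thm:order} and the absence of $K_{3,3}$. Theorem~\ref{thm:order} holds, with $w$ depending on the class, in every class of bounded expansion~\cite{Zhu09,Dvo13}. Excluding $K_{3,t}$ instead of $K_{3,3}$ only changes the parameter $s$. The same proofs therefore give the following.

\begin{theorem}\label{thm:sparse}
Let $\mathcal G$ be a class of bounded expansion in which, for some fixed $t$, no graph has $K_{3,t}$ as a subgraph. Then Theorems~\ref{thm:main} and~\ref{thm:frugal} hold for the graphs in $\mathcal G$, with constants that also depend on $\mathcal G$.
\end{theorem}

\noindent
This covers the graphs embeddable in a fixed surface. It also covers the graphs that can be drawn with a bounded number of crossings per edge: they have bounded expansion~\cite{NOW12}, and the crossing number of $K_{3,t}$ is quadratic in $t$. For example, every $1$-planar graph of maximum degree $d$ has $\chi_2\le3d/2+O(1)$.

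\subsection{Sharpness}\label{sub:sharp}

The first examples are the familiar ones, cf.~\cite{Weg77,AEH07}.

\begin{proposition}\label{prop:sharp}
For all $k\ge1$ and $d\ge2$, some planar graph of maximum degree at most $d$ needs at least $\sigma_k(d-1)$ colours in any $k$-frugal colouring.
\end{proposition}

\begin{proof}
For even $k$, take a star with $d$ leaves. For odd $k$, take a triangle with edges of multiplicity $\lfloor d/2\rfloor$ and subdivide every edge once. Each of the at least $3(d-1)/2$ new vertices is adjacent to two of the three original ones. So a colour occurs on at most $\lfloor3k/2\rfloor=(3k-1)/2$ new vertices.
\end{proof}

Finally, neither hypothesis of Theorem~\ref{thm:sparse} can be dropped.

\begin{proposition}\label{prop:limits}
The difference $\chi_2(G)-\rho(G)$ is unbounded on some class of bounded expansion, and also on the graphs with no $K_{2,2}$ subgraph.
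\end{proposition}

\begin{proof}
Recall that $\rho(G)\le3(d+1)/2$. For the first assertion, let $d$ be a multiple of $3$. Start with the seven points of the Fano plane, and for each line add $d/3$ vertices adjacent to its three points. These graphs have maximum degree $d$ and a vertex cover of size $7$, so they form a class of bounded expansion. The $7d/3$ added vertices are pairwise at distance $2$.

For the second assertion, take the incidence graph of a projective plane of order $d-1$. It is $d$-regular, has no $K_{2,2}$, and its $d^2-d+1$ points are pairwise at distance $2$.
\end{proof}

\end{document}
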